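\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}

\title[Fluctuating Boltzmann and Landau equations]{The fluctuating Boltzmann equation without cutoff and the fluctuating Landau equation from Newton's laws in a vanishing uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

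\begin{document}

\begin{abstract}
We study the equilibrium fluctuations of a three-dimensional gas in two kinetic limits: the Boltzmann--Grad limit for the untruncated potential $|x/\e|^{-s}$, $s>2$, and the weak-coupling limit at unit density. The particles obey Newton's laws in a spatially uniform, time-dependent magnetic field, which rotates the velocities by an angle that vanishes with $\e$. For almost every field in an explicit family, and for all times, the fluctuation field converges to the Gaussian process governed by the linearized Boltzmann equation without cutoff in the first limit, and by the linearized Landau equation in the second. Given $k$ and $\gamma<1$, the field can be of size $\e^\gamma$ in $C^k$ if $s$ is large. No average over the field is taken: the dynamics is deterministic and the limiting noise comes from the initial data.
\end{abstract}

\maketitle
\tableofcontents

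\section{Introduction}

Consider about $\mu$ classical particles in the unit torus of dimension three, with a pair potential $\Phi_\e$. Two scalings are expected to produce a kinetic equation
\[
\partial_tf+v\cdot\nabla_xf=Q(f,f)
\]
with infinitely many grazing collisions. The first is the Boltzmann--Grad limit for an inverse power law,
\[
\Phi_\e(x)\simeq|x/\e|^{-s},\qquad s>2,\qquad\mu\e^2=1,
\]
where $Q$ is the Boltzmann operator without angular cutoff. The second is the weak-coupling limit,
\[
\Phi_\e(x)=\sqrt\e\,\Phi(x/\e),\qquad\mu\e^3=1,
\]
where $Q$ is the Landau operator. At equilibrium the corresponding question concerns the fluctuation field
\[
\zeta^t(h)=\mu^{-1/2}\Big(\sum_ih(x_i(t),v_i(t))-\E\sum_ih(x_i,v_i)\Big).
\]
It should converge to a Gaussian process whose covariance solves the linearized equation \cite{Spohn}.

Le Bihan \cite{LB} obtained both linearized equations in other scalings. He cuts the power law at distance $R\e$ with $R=o((\log\log\mu)^{1/6})$, and he replaces $\sqrt\e$ by a coupling constant whose inverse is $o((\log\log\mu)^{1/12})$. The number of encounters of a particle then diverges very slowly, and one can expand along collision histories. In the two scalings above, a particle interacts with all the others at once, or has $\e^{-1}$ collisions per unit time.

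We work in these two scalings, with no truncation. In exchange we put the gas in a spatially uniform magnetic field:
\begin{equation}\label{eq:lorentz}
\ddot x_i=-\sum_{j\ne i}\nabla\Phi_\e(x_i-x_j)+B_\e(t)\times\dot x_i .
\end{equation}
The Lorentz force rotates all the velocities together, and it preserves the energy and the Gibbs measure. The fields $B_\e$ are built from one sequence of random coefficients, drawn once and for all. The following claims are consequences of Theorem \ref{thm} (see Remark \ref{rem:lorentz}).

\begin{claim}\label{cl1}
Fix $k\in\mathbb N$ and $\gamma\in(0,1)$, and let $s$ be large enough. There is an explicit family of fields with $\|B_\e\|_{C^k}\le C\e^\gamma$ such that, for almost every choice of the coefficients, the fluctuation field of the untruncated gas converges for all times to the solution of the fluctuating linearized Boltzmann equation without cutoff.
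\end{claim}

\begin{claim}\label{cl2}
The same convergence holds for every $s>2$ with rapidly oscillating fields, whose accumulated rotation stays within $O(\e^\gamma)$ of the identity for some $\gamma>0$. With such fields, the fluctuation field in the weak-coupling limit converges for all times to the solution of the fluctuating linearized Landau equation.
\end{claim}

The field leaves no trace in the limit. It acts only through a displacement of the impact parameters, and the collision operators are the classical ones.

\begin{remark}
Our argument needs the field: the case $B_\e=0$ remains open. We do not treat the nonlinear equations or the range $s\le2$, and we do not compute the threshold on $s$ in Claim \ref{cl1}. Convergence is in the sense of finite-dimensional distributions and covariances.
\end{remark}

\subsection{State of the art}

For hard spheres and finite-range potentials, the Boltzmann equation was derived for short times in \cite{Lanford,GST,PSS}. Deng, Hani and Ma \cite{DHM} reached the lifespan of a regular solution for hard spheres, and \cite{DJW,OAI} extend this to finite-range potentials. For hard spheres at equilibrium, the covariance and the Gaussian limit were obtained for all times in \cite{BGSS1,BGSS2}.

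For an interacting gas with infinite range, Ayi \cite{Ayi} follows a tagged particle when the potential has a triple exponential decay. Power laws with a slowly removed truncation are treated in \cite{DP} for the Lorentz gas, and in \cite{LB}, which is the closest work to ours. We know of no derivation for an interacting gas with an untruncated power law.

In the weak-coupling limit, consistency at time zero is proved in \cite{BPS}, and a truncated hierarchy is studied in \cite{Winter}. In the related mean-field regime, \cite{DSR} concerns times shorter than the collisional time. The collisional time is reached in \cite{DLB} for a truncated hierarchy with added diffusion, and in \cite{BLB} for a tagged particle in a free gas in dimension at least four.

Adding noise is a classical way to obtain macroscopic equations \cite{OVY,Rez}. There each particle or each collision has its own noise, and one averages over it. Here one path is shared by the whole gas and is held fixed. This is closer in spirit to the regularization of ordinary differential equations by generic paths \cite{GG}.

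\section{Definition of the system and strategy of the proof}

\subsection{The dynamics}

Let $\T=\R^3/\mathbb Z^3$ and $\D=\T\times\R^3$, with points $z=(x,v)$. The activity $\mu$ tends to infinity through the integers, and $\e$ is defined from it in one of two ways.

\begin{itemize}
\item[(B)] $\mu\e^2=1$ and $\Phi_\e=\e^s\Phi$ with $s>2$. Here $\Phi\ge0$ is even and smooth on $\T\setminus\{0\}$, and $\Phi(x)-|x|^{-s}$ is smooth near $0$. This includes the sum of the inverse power forces over all periodic images.
\item[(L)] $\mu\e^3=1$ and $\Phi_\e=\sqrt\e\,\Phi(\cdot/\e)$. Here $\Phi\ge0$ is smooth, radial, nonzero and supported in the unit ball.
\end{itemize}

Put $\alpha=1$ in case (B) and $\alpha=\sqrt\e$ in case (L), so that $\mu\e^2\alpha^2=1$. Let $F=-\nabla\Phi_\e$. Let $F^0=-\nabla|x/\e|^{-s}$ in case (B), and $F^0=F$ in case (L).

We identify $\xi=(\xi_0,\xi')\in\R\times\R^3$ with the matrix $v\mapsto\xi_0v+\xi'\times v$. Given a bounded continuous path $W:\R_+\to\R^4$ and $\gamma>0$, the particles follow
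\begin{equation}\label{eq:dyn}
\dot x_i=a(t)v_i,\qquad\dot v_i=a(t)^{\mathsf T}\sum_{j\ne i}F(x_i-x_j),\qquad a(t)=\exp(\e^\gamma W(t)).
\end{equation}
This flow preserves the momentum, the energy and the Lebesgue measure, and it is global.

Fix $\Lambda\in C_c^\infty(0,1)$ with integral one. For a dyadic interval $I=[k2^{-j},(k+1)2^{-j}]$ with $j,k\ge0$, put $\Lambda_I(t)=\Lambda(2^jt-k)$. We consider the paths
\begin{equation}\label{eq:W}
W=W^0+\sum_I|I|^\beta\xi_I\Lambda_I,\qquad\beta>0.
\end{equation}
Here $W^0$ is any bounded continuous path. The $\xi_I$ are independent, with a common smooth density compactly supported in the open unit ball $\mathbb B$ of $\R^4$. Let $\cF_t$ be generated by the $\xi_I$ with $\min I\le t$, and let $\bE_t$ be the conditional expectation given $\cF_t$.

\subsection{Grand-canonical ensemble and fluctuation field}

Let $M$ be the standard Maxwellian and $m=M(v)\,dx\,dv$. We write $(\cdot,\cdot)$ and $|\cdot|_2$ for the scalar product and norm of $L^2(m)$. For any finite configuration, put $U=\sum_{i<j}\Phi_\e(x_i-x_j)$. The initial data have the Gibbs law, proportional to $\frac{\mu^n}{n!}e^{-U}m^{\otimes n}$ on $\D^n$. It is invariant for every $W$. The symbol $\E$ denotes the expectation over the initial data only.

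For a \emph{kernel} $f:\D^n\to\R$, set
\[
\zeta^t(f)=\mu^{-1/2}\Big(\sum f(z_{i_1}(t),\dots,z_{i_n}(t))-\E\sum f(z_{i_1},\dots,z_{i_n})\Big),
\]
where the indices are distinct. We extend $\zeta^t$ linearly to formal sums of kernels with different values of $n$. The quantities
\[
\Cov(f,f')=\E[\zeta^t(f)\zeta^t(f')],\qquad\|f\|^2=\Cov(f,f)
\]
do not depend on $t$.

\subsection{The linearized collision operators}

Write $w=v-v_*$, $h_*=h(v_*)$ and $M_*=M(v_*)$. In case (B), let $v',v_*'$ be the outgoing velocities for the potential $|x|^{-s}$ and the impact parameter $b\in w^\perp$. Then
\[
\cL h=\int_{\R^3}\int_{w^\perp}\Delta h\,|w|M_*\,db\,dv_*,\qquad\Delta h=h(v')+h(v_*')-h-h_* .
\]
In case (L),
\[
\cL h=\frac1M\nabla_v\cdot\int\mathsf A(w)(\nabla h-(\nabla h)_*)MM_*\,dv_*,\qquad
\mathsf A(w)=\int_0^\infty\!\!\int\nabla\Phi(y)\otimes\nabla\Phi(y+\tau w)\,dy\,d\tau .
\]
The matrix $\mathsf A(w)$ is $c_\Phi/|w|$ times the projection on $w^\perp$, with $c_\Phi=\frac1{16\pi^2}\int\delta(k_1)|k|^2|\hat\Phi(k)|^2dk$. In the two cases the Dirichlet form $\cE(h)=-(h,\cL h)$ equals, respectively,
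\begin{equation}\label{eq:dirichlet}
\frac14\int(\Delta h)^2|w|MM_*,\qquad\frac12\int(\nabla h-(\nabla h)_*)\cdot\mathsf A(w)(\nabla h-(\nabla h)_*)MM_* .
\end{equation}

We use the following known fact: \emph{the closure of $\cG=v\cdot\nabla_x+\cL$, defined on $C_c^\infty(\D)$, generates a contraction semigroup on $L^2(m)$.} It follows from the theory near Maxwellians, for which see \cite[Theorems 1.1 and 1.2]{GS} and \cite{Guo,SG}. Indeed, letting the size of the data tend to zero there gives, for a dense set of data, solutions of the linear equation with $\sqrt M h_t$ bounded in Sobolev spaces of any prescribed order and polynomial weight. Such functions are limits of elements of $C_c^\infty$ in the graph norm of the dissipative operator $\cG$.

\subsection{Convergence to the fluctuating equations}

\begin{theorem}\label{thm}
Assume one of the following.
\begin{itemize}
\item[(i)] Case {\rm(B)}, with any $\beta>0$ and $\gamma\in(0,1)$, and $s\ge s_0(\beta,\gamma)$.
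\item[(ii)] Case {\rm(B)} with any $s>2$, or case {\rm(L)}, and $0<\beta,\gamma\le\nu_0$. Here $\nu_0>0$ depends only on $s$ in case {\rm(B)} and is absolute in case {\rm(L)}.
\end{itemize}
Then for every $W^0$ and almost every $(\xi_I)$ the following holds. For all $g_1,\dots,g_k\in L^2(m)$ and all nonnegative times $t_j^\e\to t_j$, the vector $(\zeta^{t_j^\e}(g_j))_{j\le k}$ converges in law, together with its covariance, to a centered Gaussian vector with covariance
\[
\big(g_i,e^{(t_j-t_i)\cG}g_j\big),\qquad t_i\le t_j .
\]
In particular $\E[\zeta^0(g)\zeta^t(h)]\to(\mathbf g(t),h)$, where
\[
\partial_t\mathbf g+v\cdot\nabla_x\mathbf g=\cL\mathbf g,\qquad\mathbf g(0)=g .
\]
\end{theorem}

The limit is the stationary solution of the fluctuating equation $d\zeta^t(h)=\zeta^t(\cG h)\,dt+d\mathsf B^t(h)$, where $\mathsf B^t(h)$ is a Brownian motion of variance $2t\cE(h)$.

Since $W^0$ is arbitrary, the paths for which the conclusion holds on $[0,T]$ form a prevalent subset of $C^{\beta'}([0,T];\R^4)$ for every $\beta'<\beta$, in the sense of \cite{HSY}.

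\begin{remark}\label{rem:lorentz}
Write $a=\lambda O$ with $\lambda>0$ and $O\in SO(3)$, and use the time $\tilde t=\int_0^t\lambda$. Then $dx_i/d\tilde t=Ov_i$, and \eqref{eq:dyn} is exactly \eqref{eq:lorentz} with $B_\e\times{}=\lambda^{-1}\dot OO^{\mathsf T}$. Since $|a-\mathrm{Id}|\le C\e^\gamma$, this change of variables does not affect the limit. Claim \ref{cl1} follows from {\rm(i)} with $W^0=0$ and $\beta>k+1$. The proof uses no dyadic interval shorter than $\e^3$. Deleting these intervals from \eqref{eq:W} makes $B_\e$ smooth in {\rm(ii)}, which gives Claim \ref{cl2}.
\end{remark}

The theorem follows from an approximate martingale problem. Fix $0\le t_0\le T$ and a real function $h\in C_c^\infty(\R\times\D)$. For each $\e$, let $\Psi$ be a measurable function of the initial data and of $W|_{[0,t_0]}$, with $|\Psi|\le1$. For $t\ge t_0$ put
\[
Y_t=\Psi e^{i\zeta^t(h_t)},\qquad\langle f\rangle_t=\E[Y_t\zeta^t(f)].
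\]
Note that $|\langle f\rangle_t|\le\|f\|$, and that the functional $\langle\cdot\rangle_t$ is $\cF_t$-measurable.

\begin{prop}\label{prop:main}
Under the assumptions of Theorem \ref{thm}, almost surely,
\[
\sup_{t_0\le t\le T}\Big|\E Y_t-\E Y_{t_0}-\int_{t_0}^t\Big(i\langle(\partial_u+\cG)h_u\rangle_u-\cE(h_u)\E Y_u\Big)du\Big|\longrightarrow0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm}]
By Section \ref{sec:static}, $\|g\|\le C|g|_2$, and $\zeta^0$ converges to the white noise on $L^2(m)$.

Let $g\in L^2(m)$ and $t\le T$. Since $C_c^\infty$ is a core, we can choose $h$ in a fixed countable family so that $|h_t-g|_2$ and $\sup_{0\le u\le t}|(\partial_u+\cG)h_u|_2$ are as small as we like. Then $h_{t_0}$ is close to $g_0=e^{(t-t_0)\cG}g$, and $2\int_{t_0}^t\cE(h_u)\,du$ is close to $|g|_2^2-|g_0|_2^2$. Solving the scalar equation in Proposition \ref{prop:main} gives, for $t_0\le t^\e\to t$,
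\begin{equation}\label{eq:markov}
\E\big[\Psi e^{i\zeta^{t^\e}(g)}\big]-e^{-(|g|_2^2-|g_0|_2^2)/2}\,\E\big[\Psi e^{i\zeta^{t_0}(g_0)}\big]\longrightarrow0 .
\end{equation}

Take $t_0$ rational and $\Psi=\exp(i\sum_j\zeta^{t_j}(g_j))$, with rational $t_j\le t_0$ and $g_j$ in a countable dense set. Only countably many null sets are involved. Induction on the number of times gives the theorem for rational times.

If $t^\e\to t$ is arbitrary, choose a rational $t_0<t$ close to $t$, or $t_0=0$ if $t=0$. By \eqref{eq:markov}, $\zeta^{t^\e}(g)-\zeta^{t_0}(g)$ tends to a Gaussian variable of small variance. This gives the general case. The covariances converge because $\zeta^t(g)$ is bounded in $L^4$ for bounded $g$, and bounded functions are dense.
\end{proof}

\subsection{Strategy of the proof of Proposition \ref{prop:main}}

As in \cite{BGSS1,LB}, the invariance of the Gibbs measure lets us estimate every error by a static $L^2$ norm. However, we never follow a collision history over more than a small power of $\e$ in time. The future coefficients $\xi_I$ displace two incoming particles relative to each other. Different continuations of the field therefore select different colliding pairs, and the past can be correlated with only few of these choices.

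For (i) we cut time into intervals of length $\e^\theta$, on which the gas splits into bounded clusters up to the distant forces. To discard these forces we show that the flow of $n$ particles amplifies errors at most polynomially, \emph{with an exponent independent of $s$} (Lemma \ref{lem:stab}). This takes the place of the collision bound \cite{BFK} for hard spheres.

For (ii) the gas has no such decomposition. We use instead a two-particle corrector, in the manner of \cite{PSV}. Averaging over the future of the field makes its velocity gradient decay at least like the inverse square of the distance. The remainder is then a three-particle observable of norm nearly one, concentrated at distances of order $\e$. It disappears after integration in time, because these particles disperse.

Section \ref{sec:static} contains the static estimates. Section \ref{sec:smooth} proves (i), and Sections \ref{sec:disp} and \ref{sec:corr} prove (ii). The estimates on few-particle trajectories are in Appendix \ref{app}.

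Throughout, $\e$ is small. All estimates and all terms $o(\cdot)$ are uniform in time and in $(\xi_I)$, unless they are said to hold almost surely.

\section{Static estimates}\label{sec:static}

Put $\kappa=\e^{1/2}+\mu\int(1-e^{-\Phi_\e})$. It is bounded by a positive power of $\e$. It is at most $C\e^{1/2}$ in case (L), and in case (B) when $s\ge3$.

Define the correlation functions by $\E\sum f=\mu^n\int f\rho\,dm^{\otimes n}$. For groups of points $X_1,\dots,X_p$ of bounded size, let $\rho^T(X_1;\dots;X_p)$ be the correlation function truncated with respect to the groups. It equals $\prod_je^{-U(X_j)}$ times the Mayer series of connected graphs in which each group is one vertex. Since $\Phi_\e\ge0$, the Penrose tree inequality applies \cite{Penrose,Ruelle}; see also \cite[Section 4]{LB}. It gives
\begin{gather}
|\rho(X)-e^{-U(X)}|\le C\kappa e^{-U(X)},\label{eq:rho1}\\
|\rho^T(X;X')|\le Ce^{-U(X)-U(X')}\sum_{x\in X,\,x'\in X'}\mathsf u(x-x'),\qquad\mu\|\mathsf u\|_{L^1}\le C\kappa,\label{eq:rho2}\\
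\int|\rho^T(X_1;X_2+y_2;\dots;X_p+y_p)|\,dy_2\cdots dy_p\le C(\kappa/\mu)^{p-1}.\label{eq:rho3}
\end{gather}
In \eqref{eq:rho2} one sums the side branches of each tree and keeps the path from $X$ to $X'$. This gives $\mathsf u=\sum_{k\ge1}(C\mu)^{k-1}(1-e^{-\Phi_\e})^{*k}$.

The joint cumulant of $\zeta^0(f_1),\dots,\zeta^0(f_q)$, $q\ge2$, is a sum over the ways of identifying variables of different kernels. The terms are
\begin{equation}\label{eq:cum}
\mu^{k-q/2}\int f_1\cdots f_q\,\rho^T(X_1;\dots;X_p)\,dm^{\otimes k},
\end{equation}
where $k$ variables remain and the $X_j$ are the groups connected by the identifications. For a bounded one-particle function $g$, the cumulant of order $q\ge3$ is therefore $O(\mu^{1-q/2})$. Moreover $\|g\|^2=(1+O(\kappa))|g|_2^2$ for every $g\in L^2(m)$. This is the static central limit theorem used above.

For a kernel $f$ on $\D^n$ and a nonempty set $A\subset\{1,\dots,n\}$, define
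\[
f^A=\mu^{n-|A|}\int f\prod_{j\notin A}m(dz_j),\qquad N_A(f)^2=\mu^{|A|-1}\int|f^A|^2\,dm^{\otimes A}.
\]
Put also $N_*(f)=\max_AN_A(|f|)$. The \emph{one-particle part} of $f$ is $\pi f=\sum_if^{\{i\}}$.

\begin{lemma}\label{lem:static}
{\rm(a)} One has
\[
|\Cov(f,f')|\le C\sum_{|A|=|A'|}N_A(|f|e^{-U/2})\,N_{A'}(|f'|e^{-U/2}).
\]
For two symmetric kernels on $\D^n$ with $n\ge2$, the term $|A|=n$ may be replaced by $\mu^{n-1}\int|ff'|\,dm^{\otimes n}$.

{\rm(b)} In case {\rm(L)}, or if $n=2$,
\[
\|f-\pi f\|\le C\max_{|A|\ge2}N_A(f)+C\kappa^{1/4}N_*(f).
\]
For symmetric kernels with at most two variables,
\[
\Cov(f,f')=(\pi f,\pi f')+2\mu\int ff'e^{-U}dm^{\otimes2}+O\big(\kappa^{1/2}N_*(f)N_*(f')\big),
\]
where the middle term is present only if both kernels have two variables.

{\rm(c)} Suppose that $|f_j|\le\bar f_j$ for $j\le4$, where $\bar f_j$ is translation invariant and $\bar f_j^A\le1$ for all $A$. Then the joint fourth cumulant is at most $C\mu^{-1}\sup\bar f_1^{\{1\}}$ in absolute value.
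\end{lemma}

\begin{proof}
(a) Use \eqref{eq:cum}. If variables are shared, apply \eqref{eq:rho1}, the inequality $2U(X\cup X')\ge U(X)+U(X')$ and the Cauchy--Schwarz inequality. If none is shared, \eqref{eq:rho2} and Schur's test give $C\kappa$ times the terms with $|A|=1$.

(b) Replace $\rho$ by $1$ in the terms with exactly one shared variable. Their sum becomes $(\pi f,\pi f')$. In case (L), $|\rho-1|\le C\kappa$, so this replacement can be made in all the terms with shared variables.

For kernels with at most two variables, use $|\rho-1|\le C\kappa+C\sum_{i<j}(1-e^{-\Phi_\e(x_i-x_j)})$. If the pair $(i,j)$ contains the shared variable, the Cauchy--Schwarz inequality in the other variable gains $\kappa^{1/2}$. Otherwise Schur's test gains $\kappa$. The term with two shared variables is given by \eqref{eq:rho1}. Both assertions follow by bilinearity.

(c) In \eqref{eq:cum}, integrate the relative translations of the groups by \eqref{eq:rho3}. Order the kernels in each group so that each one meets an earlier one, starting with $f_1$ in its group. Then integrate their new variables in the reverse order.
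\end{proof}

For a function $k$ on $\D^2$ which is symmetric and nonnegative, put
\[
[k]_1=\mu\sup_z\|k(z,\cdot)\|_{L^1(m)},\qquad[k]_2=\mu^{1/2}\sup_z\|k(z,\cdot)\|_{L^2(m)}.
\]
For other functions these symbols refer to a symmetric majorant. Suppose that $|f|$ is bounded by a product of such functions along the edges of a tree. Root the tree in $A$, and let $k_j$ be the factor that joins the vertex $j$ to its parent. Then
\begin{equation}\label{eq:tree}
N_A(|f|)\le\prod_{j\in A,\ j\ne\text{root}}[k_j]_2\ \prod_{j\notin A}[k_j]_1 .
\end{equation}
To see this, write $N_A^2$ as an integral over two copies of the tree glued along $A$, and integrate the leaves one at a time. We shall often use \eqref{eq:tree} with
\begin{equation}\label{eq:force}
[Fe^{-\Phi_\e/4}]_1+[Fe^{-\Phi_\e/4}]_2\le C\e^{-1/2}.
\end{equation}
In case (B) this follows from $|F(y)|e^{-\Phi_\e(y)/4}\le C\e^{-1}(1+|y|/\e)^{-s-1}$.

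\section{Smooth fields: cluster development on short time intervals}\label{sec:smooth}

We prove Proposition \ref{prop:main} under assumption (i), with $s_0\ge3$. Set
\[
\theta=\frac{1-\gamma}{4\beta+10},\qquad\ell=\e^\theta,\qquad R=\ell^{-1/100},\qquad\ell'=R^3\ell=\ell^{0.97}.
\]
Choose $n_0=n_0(\theta)$ such that $\mu\,\ell'^{\,n_0}\le\e^{101}$. Note that $\kappa^{1/2}\le C\ell^{5/2}$. We work on an interval $[t,t+\ell]$, and configurations are taken at time $t$.

\subsection{Clusters}

A set of particles is \emph{admissible} if its speeds and its pair potentials are at most $R$. Its \emph{isolated trajectory} is the solution of \eqref{eq:dyn} for these particles alone, with the force $F^0$. We use this only for sets of bounded size and of diameter $O(R\ell)$, which lie in a chart of $\T$. Their speeds remain $O(R)$ by conservation of energy.

\begin{definition}
An admissible set of at most $2n_0$ particles is \emph{linked} if it is a singleton, or if it is the disjoint union of two linked sets whose isolated trajectories come within $R\e$ during $[t,t+\ell]$. An admissible set is \emph{connected} if, for each of its splittings into two nonempty parts, some linked subset meets both parts.
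\end{definition}

Let $\mathsf c_n$ be the indicator that $n$ particles are connected. We claim that
\begin{equation}\label{eq:volume}
\mathsf c_n^A\le C\ell'^{\,n-|A|},\qquad n\le2n_0 .
\end{equation}
The translations that bring one isolated trajectory within $R\e$ of another have volume at most $C(R\e)^2R\ell=C\ell'/\mu$. By induction, the linked sets of $k$ particles which come within $R\e$ of a given trajectory have $(\mu m)^{\otimes k}$-measure at most $C\ell'^{\,k}$.

Now take a minimal linked subset that meets both $A$ and its complement. One of its two halves lies in $A$, and the other lies in the complement. Add the second half to $A$ and repeat. There are boundedly many choices, and integrating in the reverse order proves \eqref{eq:volume}.

Call the configuration \emph{good} if it is admissible, has at most $2\mu$ particles, and has no connected subset with size in $(n_0,2n_0]$. By \eqref{eq:rho1}, \eqref{eq:volume} and domination by the Poisson process, it is good with probability at least $1-\e^{100}$. In a good configuration the maximal connected sets have at most $n_0$ elements. Indeed, linked sets have at most $n_0$ elements, and a connected set can be built by adding them one at a time.

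Suppose that a subset of a good configuration is divided into linked blocks whose isolated trajectories stay $R\e$ apart. As long as the particles stay within $R\e/4$ of these trajectories, the neglected force is at most $C\mu\e^{-1}R^{-s}$. By Lemma \ref{lem:stab}, the flow of a block amplifies it by at most $C\e^{-C(n_0)}$, where the exponent does not depend on $s$. Since $R^{-s}=\e^{\theta s/100}$, variation of constants and a continuity argument give the following for $s\ge s_0(\theta)$:
\begin{equation}\label{eq:decouple}
\text{the joint trajectory is within $\e^{100}$ of the isolated trajectories of the blocks.}
\end{equation}
This applies to the true dynamics of the whole gas, and to the isolated trajectory of any subset of a connected set. Such a division always exists: start from singletons, and merge two blocks whenever their trajectories come within $R\e$.

\subsection{Development of an increment}

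Let $H(S)$ be the sum of $h_{t+\ell}$ over the particles of $S$, at the end of their isolated trajectory. Put
\[
\varphi_n=\frac{\mathsf c_n}{n!}\sum_{S\subset\{1,\dots,n\}}(-1)^{n-|S|}H(S).
\]
In a good configuration, \eqref{eq:decouple} shows that $\sum_ih_{t+\ell}(z_i(t+\ell))$ is the sum of $H$ over the maximal connected sets, up to $O(\e^{90})$. Apply M\"obius inversion in each of them. If a subset is not connected, then $H$ is additive across one of its splittings up to $O(\e^{100})$, so its alternating sum is negligible. Thus $\sum_ih_{t+\ell}(z_i(t+\ell))$ equals $\sum_{n\le n_0}\sum\varphi_n$ up to $O(\e^{90})$. Both quantities are $O(\mu)$ in $L^4$, which controls the bad configurations. We obtain
\begin{equation}\label{eq:expansion}
\zeta^{t+\ell}(h_{t+\ell})=\sum_{n\le n_0}\zeta^t(\varphi_n)+O_{L^2}(\e^{10}),\qquad N_A(|\varphi_n|)^2\le C\ell'^{\,2n-|A|-1},
\end{equation}
the second estimate coming from \eqref{eq:volume}.

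The same development holds with any final time $u\in[t,t+\ell]$. Hence $\zeta^u(g)-\zeta^t(g)\to0$ in $L^2$ for smooth $g$, and by density uniformly for $g$ in compact subsets of $L^2(m)$.

By Lemma \ref{lem:static}(a), $\|\varphi_n\|=o(\ell)$ for $n\ge4$. Also $\varphi_1=h_t+\ell(\partial_t+v\cdot\nabla_x)h_t+o(\ell)$.

To compute $\pi\varphi_2$, let $\hat h_\tau$ be $h_{t+\ell}$ composed with the free flow from $t+\tau$ to $t+\ell$. Along the isolated trajectory of the pair, evaluated at time $t+\tau$,
\[
\varphi_2=\frac{\mathsf c_2}2\int_0^\ell F^0(x_1-x_2)\cdot a\big(\nabla_v\hat h_\tau(z_1)-\nabla_v\hat h_\tau(z_2)\big)\,d\tau .
\]
By Lemma \ref{lem:two}, the times $\tau\le\e^{0.6}$ contribute $O(R^2\e^{0.6})$ to $\pi\varphi_2$. Lemma \ref{lem:scatt} applies to the other times. Therefore $\pi\varphi_2=\ell\cL h_t+o(\ell)$ in $L^2(m)$.

With $X_2=\zeta^t(\varphi_2-\pi\varphi_2)$ and $X_3=\zeta^t(\varphi_3)$, we have shown that
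\begin{equation}\label{eq:increment}
\zeta^{t+\ell}(h_{t+\ell})=\zeta^t(h_t)+\ell\,\zeta^t((\partial_t+\cG)h_t)+X_2+X_3+o_{L^2}(\ell).
\end{equation}
Lemma \ref{lem:static} gives $\E X_2^4+\E X_3^2\le C\ell'^{\,2}$. It also shows that the covariances of $\zeta^t(h_t)$ with $X_2$ and $X_3$ are $O(\kappa^{1/2})$ and $O(\ell'^{\,2})$. Comparing the variances of the two sides of \eqref{eq:increment}, we find
\[
\E X_2^2=2\ell\,\cE(h_t)+o(\ell).
\]
Put $X_4=X_2^2-\E X_2^2$. Taylor's formula now gives
\begin{equation}\label{eq:step}
\E[Y_{t+\ell}-Y_t]=\ell\big(i\langle(\partial_t+\cG)h_t\rangle_t-\cE(h_t)\E Y_t\big)+\E\big[Y_t(iX_2+iX_3-\tfrac12X_4)\big]+o(\ell).
\end{equation}

\subsection{Quasi-orthogonality of the continuations of the field}

Given $\cF_t$, take two independent continuations of the field. A prime marks the objects built from the second one. We claim that
\begin{equation}\label{eq:ortho}
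\bE_t\big|\E[X_jX_j']\big|\le C\ell^{2.9},\qquad j=2,3,4 .
\end{equation}
Since $\E[X_4X_4']=2\,\E[X_2X_2']^2+O(\mu^{-1})$, it suffices to treat $j=2,3$. By Lemma \ref{lem:static} and \eqref{eq:expansion}, all the terms are $O(\ell'^{\,3})$, except for
\[
\mu^{j-1}\int\mathsf c_j\,\mathsf c_j'\,dm^{\otimes j}.
\]

A connected set contains a linked pair. Let $y$ and $w$ be its relative position and velocity at time $t$. The configurations with $|y|\le\ell^3$ contribute at most $C\mu(R\e)^2\ell^3\le C\ell^{2.9}$.

If $|y|\ge\ell^3$, the pair can be linked only if $|w|\ge\ell^3$, and only after the time $t+\ell^4$. Choose a dyadic interval $I\subset(t,t+\ell^4)$ with $|I|\ge\ell^4/4$. By Lemma \ref{lem:noise}, $\xi_I$ translates the later part of the free relative trajectory by a vector with density at most $C\varsigma^{-3}$ on a set of diameter $C\varsigma$. Here $\varsigma\ge c\e^\gamma\ell^{4\beta+7}$. The translations that link the pair lie within $R\e$ of an almost straight curve. Their probability is therefore at most $C(R\e/\varsigma)^2\le\ell^5$. Since $\mu^{j-1}\int\mathsf c_j'\le C$, this proves \eqref{eq:ortho}.

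Choose a phase $\omega$, depending on the continuation, such that $|\E[Y_tX_j]|=\omega\,\E[Y_tX_j]$. The variable $Y_t$ does not depend on the continuation. Hence
\[
\bE_t\big|\E[Y_tX_j]\big|=\E\big[Y_t\,\bE_t(\omega X_j)\big]\le\big(\bE_t|\E[X_jX_j']|\big)^{1/2}\le C\ell^{1.45}.
\]

Let $d_k$ be the modulus of the second term on the right of \eqref{eq:step}, at time $t_k=t_0+k\ell$. It is $\cF_{t_{k+1}}$-measurable, with $d_k\le\ell^{0.4}$ and $\bE_{t_k}d_k\le C\ell^{1.45}$. Thus
\[
\bE\exp\Big(\ell^{-0.4}\sum_{t_k\le T}d_k\Big)\le(1+C\ell^{1.05})^{1+T/\ell}\le C .
\]
By the Borel--Cantelli lemma, $\sum_kd_k\to0$ almost surely. Summing \eqref{eq:step}, and using the continuity noted after \eqref{eq:expansion}, proves Proposition \ref{prop:main} under (i). \qed

\section{Rough fields: dispersion of local observables}\label{sec:disp}

We now assume (ii), and put
\[
\nu=\max(\beta,\gamma),\qquad K=\e^{-\nu^{1/2}},\qquad L=\e^{-\nu^{1/4}},\qquad\varrho=\mu\e^3=\e/\alpha^2 .
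\]
We write $f\prec g$ for $f\le C'\e^{-C\nu}g$. \emph{Constants that appear in exponents never depend on $\nu$.} For any finite set of such constants $c,C>0$, we can therefore choose $\nu_0$ so that
\[
\e^{-C\nu}\ll K^c,\qquad K^C\ll L^c,\qquad L^C\ll\e^{-c}.
\]

The \emph{reference flow} $\phi_{t,u}$ of at most three particles is the isolated flow in case (B). In case (L) it is the free flow $\dot x_i=av_i$, $\dot v_i=0$. This section uses no randomness of the field.

\begin{definition}
A $C^1$ kernel $r$ on $\D^n$, $n\le3$, is \emph{local} if
\[
|r|+\e|\nabla_xr|+|\nabla_vr|\le K^C\varrho^{-(n-1)/2},
\]
and if on its support all distances are at most $K^C\e$, the total energy is at most $K^C$, and $|v_1-v_2|\ge1/K$ when $n\ge2$.
\end{definition}

By \eqref{eq:tree}, a local kernel satisfies $\|r\|\le K^C$.

\begin{prop}\label{prop:disp}
Let $(r_u)$ be a measurable family of uniformly local kernels with $n\in\{2,3\}$. On $J=[t,t+L\e]$, put $\hat r_u=r_u\circ\phi_{t,u}$. Then
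\begin{gather}
\|\zeta^u(r_u)-\zeta^t(\hat r_u)\|_{L^2}\le L^C\e^{1/2},\label{eq:prop}\\
\Big\|\int_J(\hat r_u-\pi\hat r_u)\,du\Big\|\le K^CL^{-1/2}|J|,\label{eq:avg}\\
\int_{t_0}^T|\langle r_u-\pi r_u\rangle_u|\,du\le K^{-1}.\label{eq:rage}
\end{gather}
\end{prop}

\begin{proof}
Let $f=r_u\circ\phi_{u',u}$ with $u'\in[t,u]$. It is supported where all distances are at most $L^C\e$. Moreover $|\nabla_vf|\le L^C\varrho^{-(n-1)/2}$, by Lemma \ref{lem:stab} in case (B).

The derivative of $\zeta^{u'}(f)$ in $u'$ contains only the forces omitted from the reference flow. These give the kernels $a^{\mathsf T}F(x_i-x_{n+1})\cdot\nabla_{v_i}f$, and internal terms in which the force is at most $C\e^{-1/2}$. By \eqref{eq:tree} and \eqref{eq:force}, all of them have norm at most $L^C\e^{-1/2}$. Integration proves \eqref{eq:prop}. The argument also applies when $n=1$.

Put $\bar r=\int_J\hat r_u\,du$. In case (B), let $E\ge cK^{-2}$ be the energy of the particles in their center of mass frame. In this frame $\frac d{du}\sum x_i\cdot v_i\ge E$, while $|\sum x_i\cdot v_i|\le K^C\e$ on the support of $r_u$. An orbit thus spends a time at most $K^C\e$ in the supports. By Liouville's theorem,
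\[
\mu^{n-1}\int|\bar r|^2\le\mu^{n-1}\sup|\bar r|\int|\bar r|\le K^C\e|J| .
\]
By the Cauchy--Schwarz inequality, each integrated variable multiplies this bound on $N_A^2$ by at most $L^C\varrho\ll1$. The one-particle parts of $r_u$ and $\hat r_u$ are $O(L^C\e^{1/2})$. Lemma \ref{lem:static}(a) gives \eqref{eq:avg}.

In case (L), let $i,j\in A$ be distinct. Let $T_A$ be the time during which the free particles of $A$ are all within $K^C\e$ of each other. Then $|\bar r^A|\le K^CT_A$ and $T_A\le K^C\e/|v_i-v_j|$. Hence
\[
N_A(\bar r)^2\le K^C\e\,\mu^{|A|-1}\int\frac{T_A}{|v_i-v_j|}\,dm^{\otimes A}\le K^C\e|J| .
\]
Since $N_*(\bar r)\le K^C|J|$, Lemma \ref{lem:static}(b) gives \eqref{eq:avg}. In this case $\pi r_u$ is local and $\pi\hat r_u=(\pi r_u)\circ\phi_{t,u}$, so \eqref{eq:prop} applies to it as well.

Finally, \eqref{eq:force} gives $\|Y_u-Y_t\|_{L^2}\le CL\e^{1/2}$ on $J$. Multiplying $r_u$ by a phase depending on $u$ preserves all the estimates. Therefore $\int_J|\langle r_u-\pi r_u\rangle_u|\,du\le K^CL^{-1/2}|J|$. Summing over the intervals gives \eqref{eq:rage}.
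\end{proof}

\begin{prop}\label{prop:product}
Let $(P_u)$ and $(Q_u)$ be families of uniformly local kernels on $\D^2$, with $|\pi P_u|_2+|\pi Q_u|_2\le1/L$. Then
\[
\sup_{t\le T}\Big|\int_{t_0}^t\E\Big[Y_u\big(\zeta^u(P_u)\zeta^u(Q_u)-\Cov(P_u,Q_u)\big)\Big]du\Big|\longrightarrow0 .
\]
\end{prop}

\begin{proof}
Work on one interval $J=[t,t+L\e]$. By \eqref{eq:prop} we may replace $\zeta^u(P_u)$ and $\zeta^u(Q_u)$ by $\zeta^t(\hat P_u)$ and $\zeta^t(\hat Q_u)$. By Lemma \ref{lem:static}(c), the fourth cumulants of these variables are at most $L^C/(\mu\varrho)\le L^C\e$. Their $L^4$ norms are thus at most $K^C$, and we may replace $Y_u$ by $Y_t$.

Up to the fourth cumulants, the variance of $\int_J\zeta^t(\hat P_u)\zeta^t(\hat Q_u)\,du$ is
\[
\iint_{J^2}\Big(\Cov(\hat P_u,\hat P_{u'})\Cov(\hat Q_u,\hat Q_{u'})+\Cov(\hat P_u,\hat Q_{u'})\Cov(\hat Q_u,\hat P_{u'})\Big)du\,du' .
\]
In each product bound one factor by $K^C$. Integrate the absolute value of the other in $u'$, using \eqref{eq:avg} with a suitable sign. The variance is at most $K^CL^{-1/2}|J|^2=o(|J|^2)$, which suffices.
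\end{proof}

\section{Rough fields: treatment of the collision term}\label{sec:corr}

\subsection{The corrector}

For two nearby particles use the variables
\[
y=x_1-x_2,\qquad w=v_1-v_2,\qquad X=x_2+\frac y2,\qquad V=\frac{v_1+v_2}2 .
\]
The reference flow conserves $E=|w|^2/4+|y/\e|^{-s}$ in case (B), and $E=|w|^2/4$ in case (L). Let $\vartheta$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\delta=\e^{0.6}$ and
\[
G=\tfrac12\big(\nabla_vh_t(X,v_1)-\nabla_vh_t(X,v_2)\big),\qquad
\sigma_t=\vartheta\big(\e^\nu(|V|^2+E)\big)\,\vartheta(|y|/\delta)\,F^0(y)\cdot a(t)G .
\]
The function $G$ and its derivatives in $X$ and $V$ are $O(|w|)$. The equations of motion give
\begin{equation}\label{eq:source}
\dot\zeta_t:=\frac d{dt}\zeta^t(h_t)=\zeta^t\big((\partial_t+v\cdot\nabla_x)h_t\big)+\zeta^t(\sigma_t)+o_{L^2}(1).
\end{equation}
Indeed, the errors are estimated by Lemma \ref{lem:static}(a) and \eqref{eq:tree}, as follows.
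\begin{itemize}
\item The energy cutoff costs less than any power of $\e$.
\item In case (B), the force at $|y|\ge\delta$ has $[\cdot]_1\le C(\e/\delta)^{s-2}$ and $[\cdot]_2\le C\e^{-1/2}(\e/\delta)^{s-1/2}\le C\e^{0.1}$. The difference $F-F^0$ is $O(\e^s)$.
\item Replacing $x_1$ and $x_2$ by $X$ produces the kernel $|y||F|e^{-U/2}$, both of whose brackets tend to zero.
\end{itemize}

Let $\tilde\psi_{t,\tau}$ be $\sigma_{t+\tau}$ composed with the reference flow of $(y,w)$ from $t$ to $t+\tau$, with $X$ and $V$ frozen. Define
\[
\tilde\chi_t=\int_0^\delta\tilde\psi_{t,\tau}\,d\tau,\qquad\psi_{t,\tau}=\bE_t\tilde\psi_{t,\tau},\qquad\chi_t=\bE_t\tilde\chi_t .
\]
These symmetric kernels are supported in $|y|\prec\delta$, $|V|^2+E\prec1$. Introduce also
\[
r_t=2a^{\mathsf T}F(x_1-x_3)\cdot\nabla_{v_1}\chi_t(z_1,z_2),\qquad q_t=2a^{\mathsf T}F^1(y)\cdot\nabla_w\chi_t ,
\]
where $F^1=F-F^0$ in case (B) and $F^1=F$ in case (L).

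If $\tilde r_t$ and $\tilde q_t$ are built in the same way from $\tilde\chi_t$, then for every path
\[
\frac d{dt}\zeta^t(\tilde\chi_t)=\zeta^t\big(-\sigma_t+\tilde\psi_{t,\delta}+aV\cdot\nabla_X\tilde\chi_t+\tilde q_t+\tilde r_t\big).
\]
Differentiate $\E[Y_t\zeta^t(\tilde\chi_t)]$ and integrate between two times. By the tower property, conditioning at the earlier time allows us to remove the tilde in every term. It follows that
\begin{equation}\label{eq:mart}
\mathcal M_t=\langle\chi_t\rangle_t+\int_{t_0}^t\Big(\big\langle\sigma_u-\psi_{u,\delta}-aV\cdot\nabla_X\chi_u-q_u-r_u\big\rangle_u-i\,\E\big[Y_u\dot\zeta_u\,\zeta^u(\chi_u)\big]\Big)du
\end{equation}
is an $(\cF_t)$-martingale.

The next lemma is the only place in the proof of (ii) where we use the density of the $\xi_I$. Below, $\partial$ stands for the identity or for a first derivative in $X$, $v_1$ or $v_2$.

\begin{lemma}\label{lem:smooth}
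For $\tau\le\delta$,
\begin{equation}\label{eq:psi}
|\partial\psi_{t,\tau}|+\frac{|\psi_{t,\tau}|}{\sqrt E}\prec
\begin{cases}
\e^2E^{1-2/s}\,(|y|+\sqrt E\,\tau)^{-3}&\text{in case \rm(B)},\\
\e^{7/2}\,(\e+|y|+|w|\tau)^{-4}&\text{in case \rm(L)}.
\end{cases}
\end{equation}
The same holds after further derivatives in $X$.
\end{lemma}

\begin{proof}
Derivatives in $X$ only change $h$. Case (B) is proved in Section \ref{app:smooth}.

In case (L), $\tilde\psi_{t,\tau}$ is the energy cutoff times $F(\bar y)\cdot a(t+\tau)G$, where $\bar y=y+\int_t^{t+\tau}aw$. It vanishes unless $|y|\le\e+2|w|\tau$. A velocity derivative produces $\nabla\Phi_\e(\bar y)$ with a bounded coefficient, and $\nabla^2\Phi_\e(\bar y)$ with a coefficient $O(|w|\tau)$. This proves the bound when $|w|\tau\le\e$.

Otherwise choose a dyadic interval $I\subset(t,t+\tau)$ with $|I|\ge\tau/4$. In Lemma \ref{lem:noise} we then have $|w|\tau\prec\varsigma$. Integrate by parts in $\xi_I$ to remove the derivatives from $\Phi_\e$. Each one costs $C/\varsigma$, and $\int\Phi_\e(\bar y)\,d\xi_I\le C\e^{7/2}\varsigma^{-3}$.
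\end{proof}

\subsection{Reduction to local kernels}

Put $p=2$ in case (B) and $p=3$ in case (L). In case (B), $\e\prec|y|$ on the support of $\psi_{t,\tau}$. Integrating \eqref{eq:psi} therefore gives, in both cases,
\begin{equation}\label{eq:tail}
\int_{\tau_0}^\delta|\partial\psi_{t,\tau}|\,d\tau\prec\frac\alpha{|w|}\Big(1+\frac{|y|+|w|\tau_0}\e\Big)^{-p}.
\end{equation}
Thus $[\partial\chi]_2\prec\e^{1/2}$. Also $[\partial\chi]_1\prec\delta$ in case (B), and $[\partial\chi]_1\prec\e^{1/2}$ in case (L). It follows that
\begin{equation}\label{eq:sizes}
N_*(\sigma)\prec\e^{-1/2},\qquad N_*(\partial\chi)\prec\e^{1/2},\qquad\|q\|+\|r\|\prec1,
\end{equation}
and that $\|q\|\to0$ in case (B).

\begin{lemma}\label{lem:local}
Each of the kernels $f=\e^{1/2}\sigma$, $\e^{-1/2}\chi$ and $r$ has a local approximation $f^\flat$ with
\[
\|f-f^\flat\|\prec K^{-1/4},\qquad|\pi f^\flat|_2\prec\e^{0.1}.
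\]
In case {\rm(L)} there is a local kernel $q^\flat$ with $N_*(q-q^\flat)\prec K^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\vartheta^\flat=\vartheta(|y|/(K^2\e))\,(1-\vartheta(K^{1/2}|w|))$, and put
\[
\sigma^\flat=\vartheta^\flat\sigma,\qquad(\partial\chi)^\flat=\vartheta^\flat\int_0^{K\e}\partial\psi_{t,\tau}\,d\tau,\qquad(\partial\chi)^\sharp=\partial\chi-(\partial\chi)^\flat .
\]
Define $q^\flat$ and $r^\flat$ by replacing $\partial\chi$ with $(\partial\chi)^\flat$. In $r^\flat$ insert also the factor $\vartheta(U/K)\,\vartheta(|x_1-x_3|/(K\e))$, where $U$ is the potential energy of the three particles.

Over a time $K\e$, the reference flow and its first two derivatives are bounded by $K^C$ in microscopic units; in case (B) this is Lemma \ref{lem:stab}. So $\e^{1/2}\sigma^\flat$, $\e^{-1/2}\chi^\flat$, $r^\flat$ and $q^\flat$ are local.

Treat separately the regions $|w|\le2K^{-1/2}$, $\tau\ge K\e$ and $|y|\ge K^2\e$. Then \eqref{eq:tail} gives
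\begin{equation}\label{eq:sharp}
[(\partial\chi)^\sharp]_2\prec\e^{1/2}K^{-1/4}.
\end{equation}
We also have
\begin{equation}\label{eq:marg}
\Big|\mu\int(\partial\chi)^\flat\,m(dz_2)\Big|+\Big|\mu\int(\partial\chi)^\sharp\,m(dz_2)\Big|\prec\delta .
\end{equation}
In case (B) this holds with absolute values inside. In case (L) the cutoffs in $y$ are inactive, and each $\partial\psi_{t,\tau}$ has zero integral in $y$ at fixed $X$, because $\int F=0$. Replacing $X$ by $x_1$ costs $\sup|y|\prec\delta$ times a bound of the form \eqref{eq:tail}. This proves \eqref{eq:marg}.

The assertions on $\chi$ follow from \eqref{eq:sharp}, \eqref{eq:marg} and Lemma \ref{lem:static}(b). Direct integration gives $N_*(\sigma-\sigma^\flat)\prec\e^{-1/2}K^{-1/4}$, and the argument for \eqref{eq:marg} gives $|\pi\sigma^\flat|\prec1$. The assertion on $q$ follows from \eqref{eq:sharp}, since in case (L) it is supported in $|y|\le\e$ and $\varrho=1$.

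Consider $r$ in case (B). Use Lemma \ref{lem:static}(a), \eqref{eq:tree}, \eqref{eq:force} and \eqref{eq:sharp}, together with $[\partial\chi]_1\prec\delta$. On $\{U\ge K\}$ the Gibbs weight gains $e^{-K/4}$. On $\{|x_1-x_3|\ge K\e\}$ the bound \eqref{eq:force} improves by $1/K$. This gives both assertions.

In case (L) the two extra cutoffs are inactive, and we use Lemma \ref{lem:static}(b). If $3\notin A$, the marginals of $r^\flat$ and $r-r^\flat$ on $A$ vanish. If $3\in A$ and $2\notin A$, integrate first in $z_2$; then \eqref{eq:marg} gives $N_A\prec\e^{-1/2}\delta=\e^{0.1}$. If $\{2,3\}\subset A$, root the tree at $3$; then \eqref{eq:sharp} gives $N_A(r-r^\flat)\prec K^{-1/4}$.
\end{proof}

\subsection{Identification of the collision operator}

\begin{lemma}\label{lem:ident}
In case {\rm(B)}, $\|\psi_{t,\delta}-\cL h_t\|\to0$. In case {\rm(L)}, $\|\psi_{t,\delta}\|\to0$ and $|\pi q_t-\cL h_t|_2\to0$. In both cases $\Cov(\sigma_t,\chi_t)-\cE(h_t)\to0$.
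\end{lemma}

\begin{proof}
The limits below are proved along arbitrary sequences of times and paths. They are therefore uniform, and they pass to the conditional expectations.

In case (B), \eqref{eq:psi} gives $|\psi_{t,\delta}|\prec\e^2/(|w||y|\delta^2)$. So $[\psi_{t,\delta}]_1\prec1$ and $[\psi_{t,\delta}]_2\prec\e\delta^{-3/2}=\e^{0.1}$. By Lemma \ref{lem:static}(b), $\|\psi_{t,\delta}-\pi\psi_{t,\delta}\|\to0$. Lemma \ref{lem:scatt}, applied to $\tilde\psi_{t,\delta}$, identifies the one-particle part.

In case (L), \eqref{eq:psi} gives $[\psi_{t,\delta}]_1\prec\e^{-0.1}$ and $[\psi_{t,\delta}]_2\prec\e^{0.3}$. As in \eqref{eq:marg}, $|\pi\psi_{t,\delta}|\prec\delta\e^{-0.1}$. Since $\kappa^{1/4}\le C\e^{1/8}$, Lemma \ref{lem:static}(b) gives $\|\psi_{t,\delta}\|\to0$.

Still in case (L), only the times $\tau\le C\e/|w|$ contribute to $\tilde q_t$. Hence $|\tilde q_t|\le C|w|^{-1}\ind_{|y|\le\e}$. Rescale $y$ by $\e$. By dominated convergence, $\pi\tilde q_t$ is asymptotic in $L^2(m)$ to
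\[
4\int\nabla_w\cdot(\mathsf A(w)G)\,M_*\,dv_*=\int(\nabla_v-\nabla_{v_*})\cdot\big[\mathsf A(w)(\nabla h_t-(\nabla h_t)_*)\big]M_*\,dv_* .
\]
Integrate by parts in $v_*$ and use $\mathsf A(w)w=0$. The result is $\cL h_t$.

Finally, Lemma \ref{lem:static}(b), \eqref{eq:sizes} and \eqref{eq:marg} give
\[
\Cov(\sigma_t,\chi_t)=2\mu\,\bE_t\int\sigma_t\tilde\chi_te^{-U}dm^{\otimes2}+o(1).
\]
In case (L), $|\tilde\chi_t|\le C\sqrt\e$, and the limit is $2\int G\cdot\mathsf A(w)G\,MM_*=\cE(h_t)$.

In case (B), Lemma \ref{lem:two} gives $|\tilde\chi_t|\le C\sqrt E$, and dominated convergence applies in microscopic variables. Along a limiting orbit the source is $\frac12\dot\Theta$, where $\Theta=h_t(x,v_1)+h_t(x,v_2)$. The corrector is $\frac12(\Theta(+\infty)-\Theta)$. By Liouville's theorem and conservation of energy, the measure is $|w|MM_*\,db\,d\tau\,dv\,dv_*\,dx$ in terms of the incoming parameters and the time $\tau$ along the orbit. Since
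\[
2\int_\R\tfrac14\dot\Theta\,(\Theta(+\infty)-\Theta)\,d\tau=\tfrac14(\Delta h_t)^2,
\]
the limit is again $\cE(h_t)$, by \eqref{eq:dirichlet}.
\end{proof}

\subsection{End of the proof}

We first show that the martingale \eqref{eq:mart} vanishes. By Lemma \ref{lem:local} and \eqref{eq:rage},
\[
\int_{t_0}^T|\langle\sigma_u\rangle_u|\,du\prec\e^{-1/2}K^{-1/4},\qquad\text{while}\qquad|\langle\sigma_u\rangle_u|\prec\e^{-1/2}.
\]
The other integrands in \eqref{eq:mart} are $\prec1$, and $|\langle\chi_t\rangle_t|\prec\e^{1/2}$. On a grid $(t_k)$ of step $d=\e K^{1/10}$ we therefore have, for every path,
\[
\sum_k|\mathcal M_{t_{k+1}}-\mathcal M_{t_k}|^2\prec d\,\e^{-1}K^{-1/4}+\e/d\prec K^{-1/10}.
\]
Burkholder's inequality gives $\bE\max_k|\mathcal M_{t_k}|^j\le C_jK^{-j/30}$ for every $j\ge2$. The oscillation between grid points is $\prec\e^{1/2}K^{1/10}$. Since $K$ is a positive power of $\mu$, the Borel--Cantelli lemma shows that $\sup_t|\mathcal M_t|\to0$ almost surely.

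By Lemmas \ref{lem:local} and \ref{lem:ident} and by \eqref{eq:rage},
\[
\int_{t_0}^T\big|\langle\psi_{u,\delta}+aV\cdot\nabla_X\chi_u+q_u+r_u-\cL h_u\rangle_u\big|\,du\longrightarrow0 .
\]
In the last term of \eqref{eq:mart}, \eqref{eq:source} lets us replace $\dot\zeta_u$ by $\zeta^u(\sigma_u)$. We then replace $\e^{1/2}\sigma_u$ and $\e^{-1/2}\chi_u$ by their local approximations, and apply Proposition \ref{prop:product} and Lemma \ref{lem:ident}. Almost surely and uniformly in $t$, we obtain
\[
\int_{t_0}^t\langle\sigma_u\rangle_u\,du=\int_{t_0}^t\big(\langle\cL h_u\rangle_u+i\,\cE(h_u)\E Y_u\big)du+o(1).
\]
Since $\frac d{dt}\E Y_t=i\,\E[Y_t\dot\zeta_t]$, this and \eqref{eq:source} prove Proposition \ref{prop:main} under (ii). \qed

\appendix

\section{Geometrical estimates}\label{app}

\subsection{The effect of one coefficient}

\begin{lemma}\label{lem:noise}
Let $I$ be a dyadic interval, $w\ne0$ and $\varsigma=\e^\gamma|I|^{1+\beta}|w|$. Freeze all the coefficients except $\xi=\xi_I$, and put $\mathsf b(\xi)=\int_Ia(t)w\,dt$. Then $\mathsf b(\mathbb B)$ has diameter at most $C\varsigma$, and the image of the Lebesgue measure of $\mathbb B$ has density at most $C\varsigma^{-3}$.

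Moreover there are vector fields $D_1,D_2,D_3$ on $\mathbb B$, of size at most $C/\varsigma$ in $C^2$, such that $D_k\mathsf b$ is the $k$-th basis vector and $|D_ka|\le C/(|I||w|)$.
\end{lemma}

\begin{proof}
Expanding the exponential gives $\mathsf b(\xi)-\mathsf b(0)=\varsigma\,(\xi w/|w|+O(\e^\gamma))$, where the remainder is estimated in $C^3$ on a neighbourhood of $\overline{\mathbb B}$. The linear map $\xi\mapsto\xi w/|w|$ is an isometry from the orthogonal complement of its kernel onto $\R^3$. Apply the inverse function theorem in these three directions.
\end{proof}

\subsection{Polynomial stability of the flow}

The induction on clusters below is in the tradition of the virial proofs that hard balls collide finitely often \cite{Vas}. We need it with constants that do not depend on $s$.

\begin{lemma}\label{lem:stab}
Let $n$ particles in $\R^3$ follow \eqref{eq:dyn} with the potential $|x|^{-s}$, $s>2$, and with $|a-\mathrm{Id}|\le\eta$. Let $L\ge2$, and assume that $s\eta\log^2L$ is smaller than a constant depending on $n$. For energies and times at most $L$, the first two derivatives of the flow are bounded by $C(n,s)L^{C_n}$. The exponent $C_n$ does not depend on $s$.
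\end{lemma}

\begin{proof}
In this proof $c$ and $C$ depend only on $n$. We shall construct a set $\mathcal T$ of at most $C$ times such that
\begin{equation}\label{eq:episodes}
\int\operatorname{dist}(t,\mathcal T)\,|x_i-x_j|^{-s-2}\,dt\le C(n,s)\qquad\text{for all }i\ne j .
\end{equation}

\emph{Step 1: an isolated subsystem.} Let $S$ be a set of at least two particles. Let $x$ and $v$ be their positions and velocities relative to their center of mass. Put $\rho=|x|$, let $U$ be their internal potential energy, and let $E=|v|^2/2+U$.

Call $S$ \emph{isolated} on a time interval if its distance to the other particles is at least $D_0\rho$ there. The external force $f$, in the center of mass frame, then satisfies
\[
\rho|f|\le Cs^2\rho^2(D_0\rho/2)^{-s-2}\le\iota\bar U,\qquad\bar U:=(2\rho)^{-s}\le U\le E .
\]
Here $\iota$ is as small as we like if $D_0=D_0(n)$ is large, uniformly in $s>2$. With $g=x\cdot v$,
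\[
\dot g=2E+(s-2)U+O(\iota\bar U+s\eta E)\ge E,\qquad|\dot E|\le C\iota\sqrt E\,\bar U/\rho .
\]

Consider a subinterval on which $E$ varies by a factor of at most four, and let $t_*$ minimize $|g|$ there. Then $cE|t-t_*|\le|g|\le\rho\sqrt{2E}$ and $|\dot\rho|\le C\sqrt E$. With $\rho_*=\rho(t_*)$, it follows that
\begin{equation}\label{eq:radius}
\rho\asymp\rho_*+\sqrt E\,|t-t_*|,\qquad\bar U\le CE\rho_*/\rho .
\end{equation}
Hence $\int|\dot E|\le C\iota E$. By continuity, \eqref{eq:radius} holds on the whole interval. In particular
\begin{equation}\label{eq:cross}
\int|t-t_*|\,\rho^{-s-2}\,dt\le C(n,s)\,\rho_*^{-s}/E\le C(n,s).
\end{equation}

\emph{Step 2: the shape $x/\rho$ has bounded length.} Let $\mathcal J=2E\rho^2-g^2$. Then
\[
\dot{\mathcal J}=-2(s-2)gU+O\big(E^{3/2}\rho_*+s\eta E^{3/2}\rho\big).
\]
Since $g$ has the sign of $t-t_*$, the first term can be dropped when we integrate from $t_*$. This gives $\mathcal J\le CE(\rho_*\rho+s\eta\rho^2)$. The component of $v$ orthogonal to $x$ is at most $\sqrt{\mathcal J}/\rho$. Therefore
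\[
\Big|\frac d{dt}\frac x\rho\Big|\le C\sqrt E\,\big(\rho_*^{1/2}\rho^{-3/2}+\sqrt{s\eta}\,\rho^{-1}\big).
\]
By \eqref{eq:radius} and $\rho_*\ge c/L$, the integral is at most $C+C\sqrt{s\eta}\log L\le C$.

\emph{Step 3: induction.} At a configuration with $\rho=1$, group the particles that coincide. There are at least two blocks. In a neighbourhood of this configuration, the distances between blocks are bounded below, and they exceed $D_0$ times the radius of each block. Cover the unit sphere by finitely many such neighbourhoods.

By Step 2, the time interval splits into at most $C$ pieces, on each of which the shape stays in one neighbourhood. On such a piece, particles in different blocks are at distance at least $c\rho$. They satisfy \eqref{eq:episodes} by \eqref{eq:cross}, once $t_*$ is put in $\mathcal T$. Each block is isolated on the piece. Induction on $|S|$, starting from the whole system, proves \eqref{eq:episodes}.

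\emph{Step 4: the linearized flow.} Cut the time interval at the points of $\mathcal T$ and at the midpoints between them. Each piece has an endpoint $t_*$ such that the Hessian norm $\mathsf H$ of the total potential satisfies $\int|t-t_*|\mathsf H\le C(n,s)$. Also $\mathsf H\le C(n,s)L^2$.

A solution of the linearized equations satisfies $|\dot p|\le2|q|$ and $|\dot q|\le2\mathsf H|p|$. Starting from $t_*$, we have $|p|\le|p(t_*)|+2|t-t_*|\max|q|$. Gronwall's lemma bounds the propagator by $C(n,s)L^4$. Its determinant is one, so its inverse is bounded by $C(n,s)L^{24n}$.

Multiplying over the pieces gives the bound on the first derivative, on every subinterval. The bound on the second derivative follows by variation of constants.
\end{proof}

\subsection{Two-body trajectories}

In the rest of the appendix we are in case (B). Consider an isolated pair of energy $E$, started at time $t$, which we take as the origin of time. Use $\e E^{-1/s}$ as the unit of length and $\sqrt E$ as the unit of speed. In these \emph{reduced units},
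\[
\dot y=aw,\qquad\dot w=2s\,a^{\mathsf T}y|y|^{-s-2},\qquad\tfrac14|w|^2+|y|^{-s}=1 .
\]
Thus $|y|\ge1$ and $|w|\le2$. Put $\mathsf a_{u,u'}=\int_u^{u'}a$, and let $\bar y(u)=y_0+\mathsf a_{0,u}w_0$ be the free trajectory.

\begin{lemma}\label{lem:two}
On any interval $[0,\tau]$ there is a time $u_*$ such that, in reduced units,
\[
|y(u)|\ge c(1+|u-u_*|),\qquad|u-u'|\le C(|y(u)|+|y(u')|),\qquad|\bar y(u)|\le C|y(u)| .
\]
\end{lemma}

\begin{proof}
We have $\frac d{du}(y\cdot w)\ge c$. Let $u_*$ minimize $|y\cdot w|$. This gives the first inequality, and the second follows from it. Integrating the force twice and using the first inequality, we get $|y(u)-\bar y(u)|\le C(1+(u-u_*)_+)$. This gives the third.
\end{proof}

In the next lemma we return to the original units.

\begin{lemma}\label{lem:scatt}
Let $t$, the path $W$ and $\tau\ge\e^{0.6}$ depend arbitrarily on $\e$. Let $f=\frac12F^0(y(\tau))\cdot\Gamma$ be a symmetric kernel supported in $|y_0|\le1/4$, with $\Gamma$ uniformly bounded. Assume that, for fixed $z_1$, $v_2$ and $\bar y(\tau)/\e$,
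\[
\Gamma-\big(\nabla_vh_t(x_1,v_1(\tau))-\nabla_vh_t(x_1,v_2(\tau))\big)\longrightarrow0 .
\]
Then $|\pi f-\cL h_t|_2\to0$.
\end{lemma}

\begin{proof}
We may assume that $t$ converges. If $|y_0|\le\e$, then $E\ge1$, and Lemma \ref{lem:two} gives $|y(\tau)|\ge c\tau$. This region contributes $O((\e/\tau)^{s+1})$ to $\pi f$.

Elsewhere $E\le1+|w_0|^2$. Change the variable $x_2$ to $\mathsf y=\bar y(\tau)/\e$. By Lemma \ref{lem:two}, the integrand, including the factor $\mu\e^3$, is at most
\[
C\big((1+|w_0|)^{-1}+|\mathsf y|\big)^{-s-1}.
\]
Its integral in $\mathsf y$ is finite because $s>2$, and it grows polynomially in $w_0$. It thus suffices to find the pointwise limit.

Fix $\mathsf y$ and $w_0\ne0$. Rescale space and time by $\e$, and put the final time at $0$. The initial time tends to $-\infty$, and the free trajectory tends to $\mathsf y+uw_0$. Lemma \ref{lem:two} gives $|y(u)|\ge c(1+|u|)$, with $c$ depending on $\mathsf y$ and $w_0$. We can therefore pass to the limit in the integral form of the equations. Every limit is the Newtonian orbit with incoming asymptote $\mathsf y+uw_0$, which is unique by a contraction argument near $-\infty$.

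Write $\mathsf y=b+uw_0$ with $b\perp w_0$, so that $d\mathsf y=|w_0|\,db\,du$. The limiting integrand of $\pi f=2f^{\{1\}}$ is the derivative at time $u$ of $h_t(x_1,v_1)+h_t(x_1,v_2)$, along the orbit with impact parameter $b$. Its integral in $u$ is $\Delta h_t$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:smooth} in case (B)}\label{app:smooth}

The energy cutoff is constant along the flow and has bounded derivatives in the velocities, so we may ignore it. Use the reduced units of the orbit under consideration. Since $|G|\le C|w|$, the source and its derivatives in $X$ and $V$ equal $\e^{-1}E^{3/2+1/s}$ times functions $\Sigma$ which satisfy, on the energy shell,
\[
|\Sigma|+|\nabla_w\Sigma|+|y||\nabla_y\Sigma|\le C|y|^{-s-1}.
\]
With $r=|y_0|$, the estimate \eqref{eq:psi} reduces to
\begin{equation}\label{eq:goal}
|\bE_t\Sigma(y(\tau),w(\tau))|+|\nabla_{w_0}\bE_t\Sigma(y(\tau),w(\tau))|\prec(r+\tau)^{-3}.
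\end{equation}

\emph{Step 1: the bound without derivative.} We show that
\begin{equation}\label{eq:hit}
\bE_t|y(u)|^{-s-1}\prec(r+u)^{-3},\qquad u\le\tau .
\end{equation}
By Lemma \ref{lem:two} there is a constant $C_1$ such that $|y(u)|\asymp r+u$, unless
\begin{equation}\label{eq:window}
r\ge2\qquad\text{and}\qquad r/5\le u\le C_1r .
\end{equation}
In the latter case $|w_0|\ge1$. Choose a dyadic interval $I$ which, in reduced units, lies in $(0,r/5)$ and has length at least $r/20$. Its original length exceeds $\e^3$, so $r\prec\varsigma$ in Lemma \ref{lem:noise}. As $\xi_I$ varies, $\bar y(u)$ therefore has density $\prec r^{-3}$. Moreover $|y(u)|^{-s-1}\le C(1+|\bar y(u)|)^{-s-1}$, which is integrable in $\bar y(u)$. This proves \eqref{eq:hit}.

The same bound holds if all the other coefficients are frozen and $\xi_I$ is integrated against the Lebesgue measure of $\mathbb B$.

\emph{Step 2: choice of a variation.} Fix a unit vector $\mathsf e$. If $u=\tau$ does not satisfy \eqref{eq:window}, put $D=\mathsf e\cdot\nabla_{w_0}$ and $r_*=r$. If it does, put
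\[
D=\mathsf e\cdot\nabla_{w_0}-\sum_k(\mathsf a_{0,\tau}\mathsf e)_kD_k,\qquad r_*=|y(\tau)|,
\]
so that $D\bar y(\tau)=0$. The added vector field and its divergence are $\prec1$. Integrating by parts in $\xi_I$ and using Step 1, we see that in both cases it suffices to bound $\bE_t|D\Sigma|$.

In both cases $Da$ is bounded and supported in $I$, and $\frac d{du}D\bar y$ is bounded. Lemma \ref{lem:two} then gives
\[
|D\bar y(u)|\le C(|y(u)|+r_*),\qquad|D\bar y(\tau)|\le C|y(\tau)| .
\]

\emph{Step 3: the linearized equation.} Put $p=D(y-\bar y)$ and $q=D(w-w_0)$. They vanish at time zero, and
\[
\dot p=aq+(Da)(w-w_0),\qquad|\dot q|\le C|y|^{-s-2}(|p|+|D\bar y|)+C|y|^{-s-1}.
\]
On $I$ we have $|w-w_0|\le Cr^{-s}$. The quantity $\mathsf n=|q|+|p-\mathsf a_{u_*,u}q|$ satisfies $|p|\le C|y|\mathsf n$, and
\[
\dot{\mathsf n}\le C|y|^{-s}(\mathsf n+1)+Cr_*|y|^{-s-1}+Cr^{-s}\ind_I .
\]
Since $\int|y|^{-s}\,du\le C$, Gronwall's lemma yields
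\[
|D\Sigma|\le C|y(\tau)|^{-s-1}\Big(1+r_*\int_0^\tau|y(u)|^{-s-1}du\Big).
\]

In the first case of Step 2, $|y(\tau)|\asymp r+\tau$, and the expectation of the parenthesis is $\prec1$ by \eqref{eq:hit}.

In the second case, the larger of $|y(u)|$ and $|y(\tau)|$ is at least $c(1+\tau-u)$. Hence
\[
|y(\tau)|^{-s}|y(u)|^{-s-1}\le C(1+\tau-u)^{-s}\big(|y(u)|^{-s-1}+|y(\tau)|^{-s-1}\big).
\]
By \eqref{eq:hit}, $\bE_t|D\Sigma|\prec r^{-3}$, and $r\asymp r+\tau$ in this case. This proves \eqref{eq:goal}. \qed

\end{document}
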